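\documentclass[10pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bh}{\mathbf h}
\newcommand{\sd}{\mathsf d}
\newcommand{\sj}{\mathsf j}
\newcommand{\ssl}{\mathsf s}
\newcommand{\nn}{\mathbf n}

\title{Fourier's Law in a Random Billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Fourier's law for a chain of $N$ interacting bodies that forms a random billiard. The bodies move freely between collisions. Every collision in the bulk conserves energy and follows Knudsen's cosine law, and the two ends touch Maxwell thermostats at arbitrary temperatures $T_L>T_R$. The geometry is fixed, and no weak coupling or rare collision limit is taken. We show that steady states exist and that $N$ times their heat current converges to $\frac23\kappa(T_L^{3/2}-T_R^{3/2})$, with $0<\kappa<\infty$. They are locally in equilibrium at the temperature given by the stationary heat equation with conductivity $\kappa\sqrt T$, and they produce entropy along the chain as classical thermodynamics predicts. The main tool is a local form of the second law.
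\end{abstract}

\section{Introduction}

\emph{Model and results.} A random billiard is a free motion in a manifold with boundary, with a Markov reflection law in place of the specular one. Chumley and Feres \cite{CF} showed that the entropy production of its steady state is given by Clausius' formula, and observed that the moving point may represent many bodies. Their formula takes the heat currents as input. For an extended system, thermodynamics says what these currents should be: the current through a chain of length $N$ should be of order $1/N$ and proportional to the local temperature gradient. Deriving this from microscopic dynamics is a basic problem of the subject \cite{BLR}.

We solve it for a random billiard made of $N$ bodies, each confined to its own rough cell. When a body reaches one of two ports on its wall, it shares kinetic energy with a neighbor according to the cosine law. Theorem \ref{main} gives the limiting current, local equilibrium with the nonlinear temperature profile, and the spatial distribution of the entropy production. The temperature difference need not be small.

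\emph{Main technical issues.} There are three. First, randomness acts only on the boundary of the configuration space, the process is not reversible, and the energies alone are not Markov. Entropy production thus gives no direct information about the interior. We transfer it there by comparing two trajectories of one body in a common environment.

Second, no gradient structure or duality is available. We identify the conductivity by classifying the translation invariant solutions of the linearized stationary equation.

Third, the heat current is cubic in the velocities, while entropy production controls only the mean speed. Rare and very hot configurations might therefore carry the heat. We avoid this problem by never estimating the heat current in the bulk. We estimate instead the entropy that flows out of the first $k$ bodies. It increases with $k$, lies between $J/T_L$ and $J/T_R$, where $J$ is the heat current, and can be bounded in terms of collision rates and entropy production alone. For this we must show that a neighbor cannot act as a Maxwell demon by timing its collisions.

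\emph{Related work.} Random billiards with wall temperatures are studied in \cite{CoF,KY,CF,CFZ}, and the ergodic theory of Knudsen's law in \cite{CPSV}. Fourier's law is known for stochastic models with closed equations for the mean energy, such as \cite{KMP,BO}. A nonlinear heat equation was derived for a gradient model in \cite{FIS}, and equilibrium energy fluctuations of a non-gradient chain with noise were treated in \cite{OS}. For billiard chains, temperature profiles were obtained in \cite{EY} under assumptions that include local equilibrium. Gaspard and Gilbert \cite{GG} proposed to pass first to a Markov jump process by making collisions rare. See \cite{GKS,Sa,BGNST,Ol} for this program and \cite{Li} for a limit with many particles per cell. In \cite{CLO} a linear heat equation is derived for a harmonic chain with deterministic chaotic forcing. We know of no earlier proof of Fourier's law for a billiard of interacting bodies with fixed geometry and randomness only at the walls.

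Several ideas are borrowed. Entropy balances for blocks go back to Holley \cite{Ho} and appear in physics as information flow \cite{HE}. Currents are bounded by entropy production in \cite{ELS,SST}. Section \ref{s:lin} adapts Varadhan's non-gradient method \cite{Va}, with a martingale cut-off like that of \cite{GGM}. The last step, in which a chain of inequalities is forced to consist of equalities, is in the spirit of \cite{SS}. We use two substantial published results, from \cite{CPSV} and \cite{Sa}. They are stated in Section \ref{s:le}.

\emph{Organization of the paper.} Section \ref{s:def} defines the model and states the theorem. Section \ref{s:basic} collects basic facts and constructs steady states. Section \ref{s:second} proves the local second law. Section \ref{s:le} shows that the current is of order $1/N$. Section \ref{s:lin} solves the linearized problem, and Section \ref{s:proof} completes the proof.

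\section{Definitions and Main Results}\label{s:def}

Let $Q\subset\mathbb R^3$ be a bounded convex domain whose boundary is $C^2$ and contains two flat pieces in different planes. A cube with rounded edges is an example. Let $\Gamma_-$ and $\Gamma_+$, the \emph{ports}, be closed discs in the relative interiors of these pieces. The billiard table is $M=Q^N$, with $N\ge5$. Masses and Boltzmann's constant equal $1$. Body $k$ has state $z_k=(q_k,v_k)$, and we write
\[
e_k=\tfrac12|v_k|^2,\qquad H=\sum_k e_k,\qquad r_k=(|v_k|^2+|v_{k+1}|^2)^{1/2}.
\]

We divide $\partial M$ into \emph{faces}. The face $(k,+)$ is $\{q_k\in\Gamma_+\}$, for $k<N$. The face $(k,-)$ is $\{q_k\in\Gamma_-\}$, for $k>1$. The face $(k,0)$ is the rest of $\{q_k\in\partial Q\}$. On each of them body $k$ is the \emph{striker}, and $\nn$ is the inward normal at $q_k$. On $(k,\pm)$ we say that body $k\pm1$ is \emph{struck}. \emph{Bond} $k$ consists of the two faces $(k,+)$ and $(k+1,-)$.

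\begin{definition}[Knudsen chain]
The motion in $M$ is free. At a collision with striker $i$, velocities are redrawn as follows.
\begin{enumerate}
\item On $(i,0)$, the vector $v_i$ is redrawn on the sphere of radius $|v_i|$, with density proportional to $(v_i\cdot\nn)_+$.
\item On bond $k$, for $2\le k\le N-2$, the pair $(v_k,v_{k+1})$ is redrawn on the sphere of radius $r_k$ in $\mathbb R^6$, with density proportional to $(v_i\cdot\nn)_+$.
\item On the \emph{thermal} bonds $k=1$ and $k=N-1$, the pair is redrawn in $\mathbb R^6$ with density proportional to $(v_i\cdot\nn)_+e^{-\beta r_k^2/2}$. Here $\beta=\beta_L=1/T_L$ and $\beta=\beta_R=1/T_R$, respectively.
\end{enumerate}
\end{definition}

In the language of \cite{CF}, each rule is a reflection operator acting in a subspace of thermal directions. Rule 3 is the Maxwell thermostat. Rules 1 and 2 are the cosine law and satisfy reciprocity at every temperature. Rule 2 describes a port whose microscopic relief is moved by the neighboring body.

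A \emph{steady state} is an absolutely continuous stationary probability measure $\nu$ with finite mean collision rate. Its \emph{heat current} $J$ is the mean energy per unit time that enters through bond $1$. For a face $\sigma$, let $m_\sigma$ be the flux of Lebesgue measure through $\sigma$. Let $f^-$ and $f^+$ be the densities, with respect to $m_\sigma$, of the incoming and outgoing fluxes of $\nu$. Throughout, outgoing velocities are identified with incoming ones by specular reflection. The \emph{entropy production} per unit time is
\[
D=\sum_\sigma D_\sigma,\qquad D_\sigma=\int f^-\log\frac{f^-}{f^+}\,dm_\sigma .
\]
Let $D^{(k)}$ be the same sum for the marginal law of bodies $1,\dots,k$, taken over the faces that involve only these bodies.

\begin{theorem}[Fourier's law]\label{main}
Steady states exist for every $N$. There is a constant $\kappa\in(0,\infty)$, depending only on $Q$ and $\Gamma_\pm$, with the following property. Let $T_L>T_R>0$ and put
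\[
T(x)=\big((1-x)T_L^{3/2}+xT_R^{3/2}\big)^{2/3}.
\]
Then for any sequence of steady states and every $x\in(0,1)$, as $N\to\infty$:
\begin{enumerate}
\item The heat current satisfies
\[
NJ\longrightarrow \tfrac23\kappa\big(T_L^{3/2}-T_R^{3/2}\big)=-\kappa\sqrt{T(x)}\,T'(x).
\]
\item The law of any fixed number of consecutive bodies starting at $\lfloor xN\rfloor$ converges in total variation to the Gibbs law at temperature $T(x)$, that is, to independent uniform positions and Maxwellian velocities.
\item We have $D=(\beta_R-\beta_L)J$ and
\[
ND^{(\lfloor xN\rfloor)}\longrightarrow\int_0^x\kappa\sqrt T\,\Big(\frac{T'}{T}\Big)^2dy .
\]
\end{enumerate}
\end{theorem}

The constant $\kappa$ is characterized in Section \ref{s:lin}, but we do not compute it. We neither claim nor need uniqueness of the steady state. The energy exchange in Rule 2 is random, and the theorem says nothing about fully deterministic billiards.

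Constants $c,C$, and those implicit in $\lesssim$, do not depend on $N$ or on the steady state unless we say so.

\section{Basic facts about steady states}\label{s:basic}

A \emph{flight} of body $k$ is the motion between two consecutive changes of $v_k$. It ends when the body reaches the wall or is struck. Two facts are immediate from the definition.
\begin{itemize}
\item[(F1)] The direction of a new flight has a bounded density: the cosine density for a striker and the uniform one for a struck body. It is independent of everything else drawn at that collision. Until the flight ends, the other bodies evolve independently of it.
\item[(F2)] There is $h_0>0$ such that a flight of length less than $h\le h_0$ can end at a port only if it starts with the body being struck within distance $h$ of that port. After such a strike, the body heads for the plane of the port with probability $1/2$.
\end{itemize}
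Since $\partial Q$ is $C^2$, a direction drawn at the wall gives a chord longer than some $c>0$ with probability at least $1/2$.

The density $f$ of a steady state is constant along free motion, and $f^\pm$ are its boundary values. For bounded $C^1$ functions $\varphi$ with bounded gradient, and with boundary values $\varphi^\pm$,
\begin{equation}\label{stat}
\nu(v\cdot\nabla_q\varphi)+\sum_\sigma\int(f^+\varphi^+-f^-\varphi^-)\,dm_\sigma=0 .
\end{equation}
The energy emitted by the thermostats is integrable. Testing with truncations of $H$ shows that the energy they absorb is integrable too, and that the heat leaving through bond $N-1$ equals $J$.

Let $\Pi_\sigma$ be the conditional expectation under $m_\sigma$ that redraws the velocities involved in $\sigma$ at fixed energy. On every face $\Pi_\sigma f^+=f^+$. On non-thermal faces $f^+=\Pi_\sigma f^-$, and collisions $z\to z'$ occur with intensity
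\[
\rho_\sigma(dz,dz')=f^-(z)\,m_\sigma(dz)\,\Pi_\sigma(z,dz').
\]
The measure $m_\sigma(dz)\Pi_\sigma(z,dz')$ is symmetric. For an event that depends only on $z$, we write $\rho_\sigma$ for $f^-m_\sigma$ on thermal faces too.

Let $R_k$ and $D_k$ be the total collision rate and entropy production of the faces with striker $k$. Body $k$ starts at most $R_{k-1}+R_k+R_{k+1}$ flights per unit time, so $\nu(|v_k|)$ is at most a constant times this sum.

\begin{proposition}\label{exist}
A steady state exists.
\end{proposition}

\begin{proof}
In this proof constants may depend on $N$, but not on the initial state. We measure time by arclength in $M$.

\emph{Counting collisions.} Let $K$ be the expected number of port collisions among the first $m$ collisions in a unit of arclength. Boundedly many flights are longer than $h_0$, so (F2) gives $K\le C+K/2$. Every other collision aims its striker along a chord longer than $c$ with probability at least $1/2$. Such a flight is completed, or is cut short by a port collision, or is the last one. Hence the expected number of collisions per unit arclength is bounded.

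\emph{Steering.} Let $W$ be the set of wall points at distance at least $\delta$ from the planes of both ports. By compactness, if $\delta$ is small, a new flight from any point is aimed at a point of $W$ at distance at least $c$ with probability at least $c$. From $W$, it is aimed at either port with probability at least $c$. At a further cost of a constant factor per collision, we may require that an exchange leave each body a third of the pair's energy, and that a thermostat leave both energies in $[1,2]$. Each body makes at most one collision before we control it. So we can keep bodies bouncing in $W$ and make chosen bonds fire, with probability bounded below.

Start from the most energetic body and fire the bonds to its left in turn. Within bounded arclength a thermal collision occurs. If $H\ge1$, one occurs that absorbs energy at least $cH$. Hence $\E H(S)\le(1-c)H(0)+C$ for some fixed arclength $S$, and the mean waiting time for a thermal collision is bounded. Now $H$ is constant between thermal collisions and at least as large as the energy last emitted. So the long time averages of $H$ and of $H^{-1/2}$ are bounded.

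Next let $1/A\le H\le A$. Fire bonds outward from the most energetic body until all bodies are controlled and have speeds in $[c,C]$. Then fire bonds $N-1,\dots,1$ in this order. Each of these collisions fixes new final energies with bounded conditional density, so the speeds have a bounded joint density. Finally let each body bounce in $W$ at least three more times, the first bounce being non-specular by a definite angle. The last chord has a bounded density. Given that chord, so has the distance travelled, because it depends on the first bounce point with gradient bounded below. Thus the law at some fixed arclength dominates a measure of mass at least $c$ with bounded density on $\{H\le C\}$.

\emph{Conclusion.} Start from a Gibbs law and take a cluster point in $(L^\infty)^*$ of the time averages. It is invariant, and for large $A$ it dominates a nonzero absolutely continuous measure. Its countably additive part is subinvariant, hence invariant, and it integrates $H^{-1/2}$. Dividing by the speed $\sqrt{2H}$ and normalizing gives a steady state.
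\end{proof}

\section{A local second law of thermodynamics}\label{s:second}

Write $[u]_K$ for $u$ truncated to $[-K,K]$, and let $\Phi_K(u)=\int_0^u[\log t]_K\,dt$. Since $\Phi_K(f)$ is constant along free motion,
\[
\sum_\sigma\int\big(\Phi_K(f^-)-\Phi_K(f^+)\big)\,dm_\sigma=0 .
\]
Split each term into $\int\Phi_K'(f^+)(f^--f^+)\,dm_\sigma$ and a nonnegative remainder. The remainder increases to $D_\sigma$ as $K\to\infty$. The first part vanishes on non-thermal faces.

On a thermal face, $\log f^+=a-\beta r^2/2$, where $a$ depends only on variables that the collision does not change. We may subtract $[a]_K$ from $\Phi_K'(f^+)$. By dominated convergence, the first part then tends to $\beta$ times the heat entering through $\sigma$. We obtain Clausius' formula, as in \cite{CF}:
\begin{equation}\label{clausius}
D=(\beta_R-\beta_L)J .
\end{equation}

For $2\le k\le N-2$, define the \emph{entropy current}
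\[
S_k=\beta_LJ+D^{(k)} .
\]
Relative entropy decreases when we take marginals. Hence $S_k$ is nondecreasing and $\beta_LJ\le S_k\le\beta_RJ$. Moreover, for $k<k'$, the difference $S_{k'}-S_k$ is at least the entropy production of the marginal on bodies $1,\dots,k'$ at the faces counted in $D^{(k')}$ but not in $D^{(k)}$.

Let $f_k$ be the marginal density of bodies $1,\dots,k$. For the two faces $\sigma$ of bond $k$ we define a function $g_\sigma$ of these bodies. On $(k+1,-)$ it is $f_k$. On $(k,+)$ it is $(f_k^-+f_k^+)/2$, where $f_k^\pm$ are the marginals of $f^\pm$. Put
\[
\ell_\sigma(z,z')=\log\frac{g_\sigma(z')}{g_\sigma(z)},\qquad
\tilde R_k=\sum_i(\tfrac34)^{|i-k|}R_i,\qquad \tilde D_k=\sum_i(\tfrac34)^{|i-k|}D_i .
\]
We need to show that $\ell_\sigma$ is rarely large. The difficulty is the face $(k+1,-)$, where the collision times are decided by a body outside the block.

\begin{lemma}[Collision times are spread out]\label{hazard}
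Let $\sigma$ be a port face with striker $i$. Let $Y_\sigma(h)$ be the rate of collisions on $\sigma$ that end a flight shorter than $h$. For $h,b\in(0,1)$, the measure $f^-m_\sigma$ is the sum of two parts. The first has mass at most $Y_\sigma(h)+b(R_{i-1}+R_i+R_{i+1})$. The projection of the second to the variables $(|v_i|,(z_l)_{l\ne i})$ is at most $C(hb)^{-1}$ times that of $|v_i|\nu$.
\end{lemma}

\begin{proof}
Consider a flight of body $i$. Let $G(l)$ be the probability that the wall is farther than $l$ in the direction drawn. Let $\pi(l)\,dl$ be the probability that the wall is met on the port, at a distance in $dl$. If the starting point has height $a$ above the plane of the port, then $\pi(l)\le Ca/l^2\le C/l$.

By (F1) we may fix the evolution of the other bodies up to the time when they would strike $i$. The distance element $dl$ then contributes $G(l)\,dl$ to $|v_i|\nu$ and $\pi(l)\,dl$ to $f^-m_\sigma$, at the same values of the projected variables. Put the collisions with $l<h$ or $G(l)<b$ in the first part. Those with $G(l)<b$ have probability at most $b$ per flight. For all other collisions, $\pi\le C(hb)^{-1}G$.
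\end{proof}

\begin{lemma}\label{tails}
For both faces $\sigma$ of bond $k$, with $2\le k\le N-2$, and for $t>0$,
\begin{equation}\label{thin}
\rho_\sigma(\ell_\sigma>t)\le C(1+t)^{-6}\tilde R_k+E(t),\qquad\text{where }\int_0^\infty E(t)\,dt\le C\tilde D_k .
\end{equation}
\end{lemma}

\begin{proof}
Call a function of $t$ \emph{thin} if it has a bound of this form.

\emph{Step 1: ratios of speeds.} Let $l$ be either body of a port face $\sigma$ with striker $i$. Under $f^+m_\sigma$, the event $\{|v_l|<e^{-t}r\}$ has mass $O(e^{-3t}R_i)$. Therefore
\begin{equation}\label{ratio}
\rho_\sigma(|v_l|<e^{-t}r)\le Ce^{-2t}R_i+\rho_\sigma(f^->e^tf^+).
\end{equation}
The integral of the last term over $t\ge1$ is at most $D_\sigma$.

\emph{Step 2: short flights.} Let $\eta=1/20$, and suppose $\sigma$ has striker $i$ and strikes $l$. Let $U$ be the event that $q_l$ is within $e^{-t}$ of a port. A flight spends an expected length $O(te^{-t})$ in a slab of thickness $e^{-t}$. Hence
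\[
\nu(|v_l|;U)\lesssim te^{-t}(R_{l-1}+R_l+R_{l+1}).
\]
Apply Lemma \ref{hazard} with $h=e^{-(1-\eta)t}$ and $b=e^{-\eta t/4}$. Outside the event $\{|v_l|<br\}$ we have $|v_i|\le|v_l|/b$. So, for large $t$,
\[
\rho_\sigma(U)\le Y_\sigma(e^{-(1-\eta)t})+Ce^{-\eta t/4}\sum_{|i'-i|\le2}R_{i'}+\rho_\sigma(|v_l|<br).
\]
Let $\tilde Y(t)$ be the sum of $(3/4)^{|i-k|}Y_\sigma(e^{-t})$ over all port faces $\sigma$, where $i$ is the striker of $\sigma$. Each face strikes one body, and neighboring weights differ by a factor $4/3$. Hence (F2) and \eqref{ratio} give, for $t\ge t_0$,
\[
\tilde Y(t)\le\tfrac23\tilde Y((1-\eta)t)+\text{a thin function}.
\]
We also have $\tilde Y\le\tilde R_k$ and $\frac23(1-\eta)^{-6}<1$. Iterating shows that $\tilde Y$ is thin.

\emph{Step 3: a likelihood ratio.} Write $v,v'$ for the velocity of body $k$ before and after the collision. Write $y$ for the remaining variables of bodies $1,\dots,k$, which do not change. Put $\varepsilon=e^{-t/10}$. Discard the collisions with $|v|<\varepsilon r_k$ or $|v'|<\varepsilon r_k$. If $\sigma=(k+1,-)$, discard also the first part in Lemma \ref{hazard}, with $h=b=\varepsilon$. The discarded mass is thin. Let $\rho'$ be what remains. On its support, $\varepsilon\le|v|/|v'|\le1/\varepsilon$.

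If $\sigma=(k+1,-)$, the $(y,v)$ marginal of $\rho'$ has density at most $C\varepsilon^{-3}|v|f_k$. Given $z$, the density of $v'$ is at most $Cr_k^{-3}\le C|v|^{-3}$. The factor $f_k(y,v)$ cancels, and
\[
\int e^{\ell_\sigma}d\rho'\lesssim\varepsilon^{-3}\iint f_k(y,v')\int_{|v|\le|v'|/\varepsilon}|v|^{-2}\,dv\,dv'\,dy\lesssim\varepsilon^{-4}\nu(|v_k|).
\]
If $\sigma=(k,+)$, the marginal has density at most $2|v\cdot\nn|g_\sigma$, and $v'$ has density at most $C|v'\cdot\nn||v|^{-4}$. The same computation gives the bound $C(1+t)R_k$. Markov's inequality finishes the proof.
\end{proof}

Let $\hat\rho_\sigma$ be the symmetric measure obtained from $\rho_\sigma$ by replacing $f^-(z)$ with $\min(f^-(z),f^-(z'))$. For a bounded antisymmetric function $A(z,z')$ on a non-thermal face,
\begin{equation}\label{CS}
\Big|\int A\,d\rho_\sigma\Big|\le2\|A\|_\infty D_\sigma+2\sqrt{D_\sigma}\,\|A\|_{L^2(\hat\rho_\sigma)} .
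\end{equation}
To see this, symmetrize and use $|a^2-b^2|=(a-b)^2+2\min(a,b)|a-b|$ for $a,b\ge0$, together with $\int(\sqrt{f^+}-\sqrt{f^-})^2dm_\sigma\le D_\sigma$.

\begin{proposition}[Local second law]\label{local}
For $2\le k\le N-2$,
\begin{align}
S_k&\le\sum_{\sigma\in\text{bond }k}\int[\ell_\sigma]_{\sqrt N}\,d\rho_\sigma+C\big(N^{-5/2}\tilde R_k+\tilde D_k\big),\label{S1}\\
S_k&\lesssim(\tilde D_k\tilde R_k)^{1/2}+\sqrt N\,\tilde D_k+N^{-5/2}\tilde R_k .\label{S2}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{stat}, $v\cdot\nabla_qf_k$ is the projection of $(f^+-f^-)m_{(k+1,-)}$ to bodies $1,\dots,k$. Integrate $v\cdot\nabla_q\Phi_K(f_k)$. As in the proof of \eqref{clausius}, the faces that involve only these bodies contribute $S_k$ in the limit. Thus $S_k$ is the limit of
\[
\int\big(\Phi_K(f_k^+)-\Phi_K(f_k^-)\big)\,dm_{(k,+)}+\int\Phi_K'(f_k)(f^+-f^-)\,dm_{(k+1,-)},
\]
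where the first integral is over bodies $1,\dots,k$. Since $\Phi_K''(u)\le1/u$,
\[
\Phi_K(b)-\Phi_K(a)\le\Phi_K'(\tfrac{a+b}2)(b-a)+C(\sqrt b-\sqrt a)^2 .
\]
So the expression above is at most
\[
CD_k+\sum_\sigma\int\big(\Phi_K'(g_\sigma(z'))-\Phi_K'(g_\sigma(z))\big)\,d\rho_\sigma .
\]
The positive and negative parts of the integrand increase to those of $\ell_\sigma$. Hence $S_k\le CD_k+\sum_\sigma\int\ell_\sigma\,d\rho_\sigma$, and \eqref{thin} gives \eqref{S1}.

We have $\hat\rho_\sigma(|\ell_\sigma|>t)\le2\rho_\sigma(\ell_\sigma>t)$. Hence, for $A\ge0$,
\begin{equation}\label{UI}
\int_{|\ell_\sigma|>A}[\ell_\sigma]_{\sqrt N}^2\,d\hat\rho_\sigma\lesssim(1+A)^{-4}\tilde R_k+\sqrt N\,\tilde D_k .
\end{equation}
Taking $A=0$ and using \eqref{CS} gives \eqref{S2}.
\end{proof}

\section{Local equilibrium and the order of the current}\label{s:le}

Let $P_k$ average over the position and direction of body $k$. Let $P_{k,k+1}$ average over $q_k$, $q_{k+1}$ and the sphere of radius $r_k$. Write $\|u\|_w^2=\int wu^2$, and let $\|\cdot\|_\sigma$ be the norm of $L^2(m_\sigma)$. Put
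\[
\cE_k(u)=\|(1-P_{k,k+1})u\|_{r_k}^2 .
\]
We use this notation for Lebesgue measure, for Gibbs measures and for uniform measures on energy shells. The function $P_{k,k+1}u$ is symmetric in the two bodies, so
\begin{equation}\label{move}
\big|\,\|u\|_{|v_{k+1}|}-\|u\|_{|v_k|}\big|\le2\cE_k(u)^{1/2}.
\end{equation}
For $\psi=\sqrt f$ and $\psi^\pm=\sqrt{f^\pm}$, let
\[
\cE_k=\cE_k(\psi),\qquad \cA_k=\|(1-P_k)\psi\|_{|v_k|}^2,\qquad
\cT_k=\sum_{\sigma\text{ with striker }k}\ \sum_\pm\|\psi^\pm-P_k\psi\|_\sigma^2 .
\]

We use the following result of Comets, Popov, Sch\"utz and Vachkovskaia \cite[Theorems 2.2, 2.4, 2.5]{CPSV}. The unit speed billiard in $Q$ with the cosine law preserves the uniform measure and is reversible up to the sign of the velocity. Its law converges to the uniform measure in total variation, uniformly in the initial state. By interpolation between $L^1$ and $L^\infty$, its transition operator for some path length $l_0$ has $L^2$ norm at most $1/2$ on functions of mean zero.

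\begin{proposition}\label{hypo}
$\sum_k(\cA_k+\cT_k+\cE_k)\le CD$.
\end{proposition}

\begin{proof}
\emph{Step 1: one body.} Let $\cW_k$ be the sum of $\|(1-P_k)\psi^+\|_\sigma^2$ over the faces that strike $k$. We claim that
\begin{equation}\label{one}
\cA_k+\cT_k\lesssim B_k:=D_k+\big(\cW_k(D_{k-1}+D_{k+1})\big)^{1/2}.
\end{equation}
Let $\xi_t,\xi_t'$ be two stationary cosine law billiards in $Q$, with a common speed, run for path length $l_0$. They are auxiliary paths that interact with nothing. Let $\mathbf E$ denote expectation followed by integration over the speed against $|v|^3d|v|$. Up to constants, $\mathbf E$ turns initial or final values into integrals against $|v_k|dz_k$. It turns time integrals into integrals against $dz_k$, and sums over wall collisions into flux integrals. Put
\[
w(t)=\int\big(\psi(\xi_t,\eta)-\psi(\xi_t',\eta)\big)^2d\eta ,
\]
where $\eta$ stands for the states of all bodies other than $k$.

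The integrand is constant along free motion. So between collisions of the two paths, $w'$ is a sum of boundary terms from the faces of the other bodies. A face that does not strike $k$ applies the same Markov operator to $f(\xi_t,\cdot)$ and $f(\xi_t',\cdot)$. This decreases the Hellinger distance, so its contribution is nonpositive. The faces that strike $k$ contribute at most
\[
\phi(t)=2\sum_\sigma\int|\psi^+(\xi_t)-\psi^+(\xi_t')|\,\big(|\psi^+-\psi^-|(\xi_t)+|\psi^+-\psi^-|(\xi_t')\big),
\]
where the integral is against the flux in $\eta$. By the Cauchy--Schwarz inequality, $\mathbf E\int\phi\,dt\lesssim B_k$.

On a face with striker $k$, the function $\psi^+$ does not depend on the direction of $v_k$. So when one of the paths hits the wall, $\sqrt w$ jumps by at most $\delta=\|\psi^+-\psi^-\|_{L^2(d\eta)}$. Moreover $\mathbf E\sum\delta^2\lesssim D_k$. If the two paths have $n$ collisions in all, then
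\[
\sup_tw\le3w(0)+3n\sum\delta^2+3\int\phi\,dt .
\]
The number of collisions of a path has uniformly bounded moments, given its state at any one time or at any one collision. This follows from the Markov property and reversibility.

First take the paths with a common initial state and otherwise independent. Then $\mathbf E\sup w\lesssim B_k$. The mean of the final value of $w$ is twice a conditional variance, which is at least $c\cA_k$ by the choice of $l_0$. Thus $\cA_k\lesssim B_k$. Next take the paths independent. Then $\mathbf E[n\sup w]\lesssim\cA_k+B_k$. Summing the values of $w$ just before and after the collisions of $\xi$ gives, on average, at least $c\cT_k$. This proves \eqref{one}.

\emph{Step 2: two bodies.} On $(k,+)$, the function $\psi^+$ depends on $(v_k,v_{k+1})$ only through $r_k$. Averaging it over $q_k\in\Gamma_+$ gives a function $G$ of $q_{k+1}$, $r_k$ and the other bodies, with
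\[
\|\psi-G\|_{|v_k|}^2\lesssim\cA_k+\cT_k .
\]
The face $(k+1,-)$ gives in the same way a function $G'$ of $q_k$, $r_k$ and the other bodies, which approximates $\psi$ with weight $|v_{k+1}|$. Both speeds exceed $r_k/2$ on a fixed fraction of the sphere. Hence $\|G-G'\|_{r_k}^2$ is bounded by the sum of the two errors. Since $G$ and $G'$ depend on different positions, both are equally close to $P_{k,k+1}G$. Therefore
\[
\cE_k\lesssim\cA_k+\cT_k+\cA_{k+1}+\cT_{k+1}.
\]

\emph{Step 3.} On a face with striker $i=k\pm1$, replace $\psi^+$ by $P_i\psi$. This gives
\[
\cW_k\lesssim\cT_{k-1}+\cT_{k+1}+\cE_{k-1}+\cE_k .
\]
The finite sum $X$ in the statement therefore satisfies $X\lesssim D+\sqrt{DX}$.
\end{proof}

The \emph{temperature} of a block of $n$ consecutive bodies is $\theta=\frac1{3n}\sum|v_k|^2$. Let $\mu_n$ be the uniform probability measure, positions included, on the shell $\{\theta=1\}$.

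\begin{lemma}\label{gap}
For $n\ge2$, $\operatorname{Var}_{\mu_n}(u)\le Cn^2\sum_{k<n}\cE_k(u)$. On the shell of temperature $\theta$, the same bound holds for $\sqrt\theta\operatorname{Var}(u)$.
\end{lemma}

\begin{proof}
For functions of the energies alone this is Sasada's theorem \cite[Theorem 1]{Sa}, with shape parameter $3/2$ and rate exponent $1/2$. It states that the chain which redraws adjacent pairs of energies from their conditional law, at rate $(e_k+e_{k+1})^{1/2}$, has spectral gap at least $c\sqrt\theta/n^2$.

Apply this with positions and directions fixed. It bounds $\|u-\bar u\|^2$, where $\bar u$ is the average of $u$ over the energies. The Efron--Stein and Cauchy--Schwarz inequalities give
\[
\operatorname{Var}\bar u\le\sum_k\|(1-P_k)\bar u\|^2\lesssim\mu_n(r_1^{-1})\sum_k\cE_k(u),
\]
and $\mu_n(r_1^{-1})\le C$. The second statement follows by scaling.
\end{proof}

Let $c_a$ be the mean of $|v|^a$ for a standard Gaussian vector $v$ in $\mathbb R^3$.

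\begin{proposition}\label{apriori}
For large $N$ we have $c\le NJ\le C$ and $R_k\le C$ for all $k$. For $0<a\le1$,
\[
\nu(|v_1|^a)\to c_aT_L^{a/2},\qquad\nu(|v_N|^a)\to c_aT_R^{a/2}.
\]
\end{proposition}

\begin{proof}
Consider the outgoing flux on $(1,+)$. By Proposition \ref{hypo}, the law of $|v_1|$ under the measure $|v_1|\nu$ is within squared Hellinger distance $CD$ of $b_N$ times the corresponding measure for the Maxwellian at $T_L$. Here $b_N\ge0$ is a constant. Since $\nu(1\le|v_1|\le2)\le1$, we get $b_N\lesssim1+D$. Now \eqref{move}, Proposition \ref{hypo} and \eqref{clausius} give
\[
\nu(|v_k|)\lesssim1+kJ,\qquad R_k\lesssim\nu(|v_k|)+\cT_k\lesssim1+kJ .
\]

Suppose $J\ge1/N$. We have $S_k\ge\beta_LJ$ and $\sum_k\tilde D_k\lesssim J$. In \eqref{S2}, the last term is $o(J)$. The second term exceeds a small multiple of $J$ for only $O(\sqrt N)$ values of $k$. For the other values, $\tilde D_k\gtrsim J^2/(1+kJ)$. Summing over $k$ gives
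\[
J\gtrsim J\log\frac{1/J+N-2}{1/J+C\sqrt N}.
\]
This forces $J\lesssim1/N$ for large $N$. Hence $R_k\le C$ and $D\to0$.

The speed of body $1$ changes only at thermal collisions. A speed $u$ is kept for a mean time at most $C/u$, since the body reaches its port after a bounded mean distance. So $\nu(|v_1|<\varepsilon)\lesssim\varepsilon^2$. It follows that $b_N\to1$, which gives the limits at the left end. The right end is treated in the same way. Finally, by \eqref{move},
\[
c\le\big(\nu(|v_1|)^{1/2}-\nu(|v_N|)^{1/2}\big)^2\lesssim ND .
\]
Hence $NJ\ge c$.
\end{proof}

For a block of $n$ bodies, let $\bar f$ be the average of $f$ over the energy shell of the block, with the other bodies fixed. The last three results give local equilibrium, uniformly in the position of the block:
\begin{equation}\label{LE}
\int\sqrt\theta\,|f-\bar f|+\sum_{\sigma\text{ inside the block}}\int|f^\pm-\bar f|\,dm_\sigma\le C_nN^{-1/2}.
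\end{equation}

\section{Linearized steady states}\label{s:lin}

In this section the bodies are indexed by $\mathbb Z$ and there are no thermostats. Let $\mu$ be the Gibbs measure at temperature $1$, with expectation $\E$. Now $m_\sigma$ denotes the flux of $\mu$, with inner product $\langle\cdot,\cdot\rangle_\sigma$. For a finite interval $\Lambda$, let $\cF_\Lambda$ be the $\sigma$-algebra of its bodies and $H_\Lambda$ their energy. Let $\tau_b$ be the shift by $b$. Put $\gamma=3/2$, the mean and the variance of $e_k$.

\begin{definition}\label{lss}
A \emph{linearized steady state} $\bh$ assigns to each finite interval $\Lambda$ an $\cF_\Lambda$-measurable function $h_\Lambda\in L^2(\sqrt{H_\Lambda}\,\mu)$ with $\E[h_\Lambda|H_\Lambda]=0$. It also assigns $\cF_\Lambda$-measurable incoming values $h_\Lambda^\sigma\in L^2(m_\sigma)$ to the faces inside $\Lambda$. We require the following.
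\begin{enumerate}
\item[(L1)] The family is translation covariant. For $\Lambda'\subset\Lambda$, the conditional expectations of $h_\Lambda$ and $h_\Lambda^\sigma$ given $\cF_{\Lambda'}$ differ from $h_{\Lambda'}$ and $h_{\Lambda'}^\sigma$ by one and the same function of $H_{\Lambda'}$.
\item[(L2)] The quantities $\cE_k(h_\Lambda)$ and $\|h_\Lambda^\sigma-P_kh_\Lambda\|_\sigma$, where $k$ is the striker of $\sigma$, are uniformly bounded.
\item[(L3)] Equation \eqref{stat} holds with $h_\Lambda\mu$, $h_\Lambda^\sigma$, $\Pi_\sigma h_\Lambda^\sigma$ in place of $\nu$, $f^-$, $f^+$, for all compactly supported $C^1$ functions $\varphi$ of the interior bodies of $\Lambda$.
\end{enumerate}
\end{definition}

These families form a vector space. Adding a function of $H_\Lambda$ to $h_\Lambda$ and to all the $h_\Lambda^\sigma$ affects neither (L2) nor (L3). The functions $(1-\Pi_\sigma)h_\Lambda^\sigma$ form a martingale in $\Lambda$ that is bounded in $L^2(m_\sigma)$. Let $\xi_\sigma$ be its limit. The \emph{dissipation}, \emph{current} and \emph{slope} of $\bh$ are
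\[
\sd=\frac12\sum_{\sigma\text{ with striker }0}\|\xi_\sigma\|_\sigma^2,\qquad
\sj=\sum_{\sigma\in\text{bond }0}\langle\xi_\sigma,e_0\rangle_\sigma,\qquad
\ssl=\frac1\gamma\E[h_\Lambda(e_1-e_0)] .
\]
The last expression does not depend on $\Lambda\supset\{0,1\}$.

\begin{proposition}\label{liouville}
Every linearized steady state satisfies $\sd=-\sj\,\ssl$. Moreover, for $a>0$,
\[
\E[h_\Lambda(|v_1|^a-|v_0|^a)]=\tfrac a2c_a\ssl .
\]
\end{proposition}

\begin{proof}
Constants may depend on $\bh$. Let $h=h_{[-4L,4L]}$ and $h_{a,b}=\E[h|\cF_{[a,b]}]$. Put $V=(H_{[-4L,4L]}/L)^{1/2}$. Lemma \ref{gap} gives $\E[Vh^2]\lesssim L^3$. If $[a,b]\subset[-3L,3L]$, at least $L$ bodies are integrated out, so
\[
\E[V^{-1}|\cF_{[a,b]}]\lesssim(1+H_{[a,b]}/L)^{-1/2}.
\]
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{growth}
\E\big[(1+H_{[a,b]}/L)^{1/2}h_{a,b}^2\big]\lesssim L^3 .
\end{equation}
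Below, $a$ ranges over $(-2L,-L]$ and $b$ over $[L,2L)$. We write $\operatorname{av}$ for the average over these ranges.

\emph{Step 1: local observables.} Put $t_b=\E[h(e_b-\gamma)]/\gamma$. Then $t_{b+1}-t_b=\ssl$ by (L1), and $\operatorname{av}t_b=O(L)$ by \eqref{growth}. Let $\Theta\in L^4(\mu)$ have mean zero and depend on $n_0$ consecutive bodies, including body $0$. Let $H_{n_0}$ be their energy. We claim that
\begin{equation}\label{BG}
\operatorname{av}\E[h\,\tau_b\Theta]=\E[\Theta H_{n_0}]\operatorname{av}t_b+o(L).
\end{equation}
After subtracting a multiple of $e_0-\gamma$, we may assume $\E[\Theta H_{n_0}]=0$. Take a larger interval of $n$ bodies, with energy $H_n$, and let $\Theta_n=\E[\Theta|H_n]$.

Conditional expectation maps the normalized Laguerre polynomial of degree $i$ in $H_{n_0}$ to a multiple of the one in $H_n$. The square of the multiplier is $\prod_{l<i}(\gamma n_0+l)/(\gamma n+l)$. Degrees $0$ and $1$ are absent from $\Theta$, so $\|\Theta_n\|_2=O(1/n)$.

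Since $\Theta-\Theta_n$ has mean zero given $H_n$, (L1) shows that $\E[h\,\tau_b(\Theta-\Theta_n)]$ is a constant independent of $b$ and $L$. Shifts of $\Theta_n$ by $n$ or more are independent. So \eqref{growth} gives
\[
|\operatorname{av}\E[h\,\tau_b\Theta_n]|\lesssim L^{3/2}(n/L)^{1/2}\|\Theta_n\|_2\lesssim L/\sqrt n .
\]
This proves \eqref{BG}. The same statement holds with $a$ in place of $b$. Subtracting the two statements for $\Theta=|v_0|^p-c_p$ proves the second assertion of the proposition, because $\operatorname{Cov}(|v_0|^p,e_0)=pc_p/2$.

\emph{Step 2: martingale increments.} Let $\Delta_b=h_{a,b}-h_{a,b-1}$. We claim that
\begin{equation}\label{incr}
\operatorname{av}\|\Delta_b\|_{r_b}^2\lesssim L^2 .
\end{equation}
By orthogonality and \eqref{growth}, $\operatorname{av}\|\Delta_b\|_{|v_{b+1}|}^2=c_1\operatorname{av}\E\Delta_b^2\lesssim L^2$.

Next, $\cE_k(\Delta_{b+1})\le C$ for $a\le k<b$. So \eqref{move} gives $\|\Delta_{b+1}\|_{|v_b|}\le\|\Delta_{b+1}\|_{|v_i|}+CL$ for $i\in[-L,0]$. Average the square over $i$. The resulting weight is $\cF_{[a,0]}$-measurable, so it preserves the orthogonality of the increments. It is also at most $C(H_{[a,0]}/L)^{1/2}$. Hence \eqref{growth} gives $\operatorname{av}\|\Delta_{b+1}\|_{|v_b|}^2\lesssim L^2$.

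Finally, $\cE_b(\Delta_b+\Delta_{b+1})=\cE_b(h_{a,b+1})\le C$. On the region where both $|v_b|$ and $|v_{b+1}|$ exceed $r_b/2$, both increments have been bounded. This bounds $P_{b,b+1}(\Delta_b+\Delta_{b+1})$, and therefore $\Delta_b+\Delta_{b+1}$, with weight $r_b$. Where $|v_{b+1}|\ge|v_b|$ we use the first bound on $\Delta_b$. Elsewhere we write $\Delta_b=(\Delta_b+\Delta_{b+1})-\Delta_{b+1}$. This proves \eqref{incr}.

\emph{Step 3: the energy identity.} Let $g=h_{a,b}$. By (L3), $v\cdot\nabla_qg$ is the projection of $-\sum\xi_\sigma m_\sigma$, summed over $\sigma=(a-1,+)$ and $(b+1,-)$. It belongs to $L^2(\mu)$. The boundary values $g^-$ and $g^+$ are the conditional expectations of $h^\sigma$ and $\Pi_\sigma h^\sigma$. Integrate $v\cdot\nabla_q(g^2/2)$ along straight lines.

A face inside $[a,b]$ contributes $\frac12\|\E[\xi_\sigma|\cF_{[a,b]}]\|_\sigma^2$. By martingale convergence these terms add up to $(b-a)\sd+o(L)$. The face $(b,+)$ contributes $\langle\xi_\sigma,(g^-+g^+)/2\rangle_\sigma$, and the face $(b+1,-)$ contributes $\langle\xi_\sigma,g\rangle_\sigma$. By (L2), we may replace the second factor by $P_bg$ in both, with error $O(1)$. The left end is similar. Thus
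\begin{equation}\label{energy}
(b-a)\sd+\sum_{\sigma\in\text{bond }b}\langle\xi_\sigma,P_bg\rangle_\sigma+\sum_{\sigma\in\text{bond }a-1}\langle\xi_\sigma,P_ag\rangle_\sigma=o(L).
\end{equation}

Approximate the $\xi_\sigma$, within $\varepsilon$ and covariantly, by bounded local functions $\xi_\sigma'$ with $\Pi_\sigma\xi_\sigma'=0$. On bond $b$ the function $h_{a,b-1}$ is $\Pi_\sigma$-invariant. So the error there is $\langle\xi_\sigma-\xi_\sigma',P_b\Delta_b\rangle_\sigma$, which is $O(\varepsilon L)$ on average by \eqref{incr}.

The main term has the form
\[
\sum_\sigma\langle\xi_\sigma',P_bg\rangle_\sigma=\E[g\,\tau_b\Theta]=\E[h\,\tau_b\Theta].
\]
Here $\Theta$ is a local function of bodies with indices at most $0$, and $|\Theta|\lesssim1+|v_0|$. Because $\Pi_\sigma\xi_\sigma'=0$, the function $\Theta$ is orthogonal to $1$ and to $e_k$ for $k<0$. Also $\E[\Theta e_0]=\sj+O(\varepsilon)$. By \eqref{BG}, the first sum in \eqref{energy} averages to $\sj\operatorname{av}t_b+O(\varepsilon L)+o(L)$.

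By symmetry, the second sum averages to $-\sj\operatorname{av}t_a$ with the same errors. The sign changes because $e_{a-1}+e_a$ is $\Pi_\sigma$-invariant. Since $t_b-t_a=(b-a)\ssl$, we obtain $\sd+\sj\ssl=0$.
\end{proof}

The product of two linearly independent linear forms takes both signs. Since $\sd\ge0$, the forms $\sj$ and $\ssl$ are linearly dependent. In the next section we construct a linearized steady state with $\sj\ne0$ and $\ssl\ne0$. Consequently there is $\kappa\in(0,\infty)$ such that
\begin{equation}\label{kappa}
\sj=-\kappa\ssl,\qquad\sd=\kappa\ssl^2\qquad\text{for every linearized steady state.}
\end{equation}
This defines $\kappa$ in terms of $Q$ and $\Gamma_\pm$ alone.

\section{Proof of Fourier's law}\label{s:proof}

\subsection{Macroscopic profiles}

Let $a\in\{2/3,1\}$, and let $0\le\zeta\le1$ be invariant under $P_{k,k+1}$. The function $|v_{k+1}|^a-|v_k|^a$ is annihilated by $P_{k,k+1}$. Integrating it against $\zeta(\psi^2-(P_{k,k+1}\psi)^2)$ gives
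\begin{equation}\label{crude}
\big|\nu\big(\zeta(|v_{k+1}|^a-|v_k|^a)\big)\big|\lesssim\cE_k^{1/2}\,\nu(\zeta r_k^{2a-1})^{1/2}.
\end{equation}
Recall that $\sum_k\cE_k\lesssim1/N$. So every sequence of steady states has a subsequence along which, with $k=\lfloor xN\rfloor$,
\[
NJ\to j>0,\qquad NS_k\to S(x),\qquad\frac{\nu(|v_k|)}{c_1}\to\varrho(x),\qquad\frac{\nu(|v_k|^{2/3})}{c_{2/3}}\to\omega(x).
\]
The function $S$ is nondecreasing, with values in $[\beta_Lj,\beta_Rj]$. The last two limits are uniform and belong to $H^1(0,1)$. By Proposition \ref{apriori},
\[
\varrho(0)=\sqrt{T_L},\qquad\varrho(1)=\sqrt{T_R},\qquad\omega=\varrho^{2/3}\text{ at }0\text{ and }1 .
\]
It suffices to identify these limits.

\subsection{The first order correction to local equilibrium}

Fix $I=[x_1,x_2]\subset(0,1)$, with $S$ continuous at both endpoints. For a function $u$, put $\partial_Iu=(u(x_2)-u(x_1))/|I|$. Let $\langle\cdot\rangle$ denote the average over blocks of $n$ bodies that start in $NI$, and over the bonds $k$ of the block at distance at least $\sqrt n$ from its ends. Let $\operatorname{Lim}$ denote the limit $N\to\infty$ followed by $n\to\infty$, along suitable subsequences. By \eqref{LE}, $\operatorname{Lim}\langle\nu(\sqrt\theta)\rangle$ is the mean $\bar\varrho$ of $\varrho$ over $I$.

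\begin{proposition}\label{blowup}
Let $\chi\ge0$ be smooth on $(0,\infty)$, with $\chi$ and $\theta\chi'(\theta)$ bounded. There is a linearized steady state such that:
\begin{enumerate}
\item[(a)] $\sd\le\partial_IS\cdot\operatorname{Lim}\langle\nu(\chi(\theta)^2\sqrt\theta)\rangle$;
\item[(b)] $\frac a2c_a\ssl=\operatorname{Lim}N\big\langle\nu\big(\chi(\theta)\theta^{(1-a)/2}(|v_{k+1}|^a-|v_k|^a)\big)\big\rangle$ for $a\in\{2/3,1\}$;
\item[(c)] if $\chi=1$, then $\sj\ge|I|^{-1}\int_IS$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may depend on $I$ and $\chi$.

\emph{Construction.} Rescale a block to temperature $1$ by the map $z\mapsto\hat z=(q,v/\sqrt\theta)$. Push forward $\chi\sqrt\theta\,\nu$, and $\chi f^-m_\sigma$ for the faces inside the block, and average over the blocks. Let $F$ and $F^\sigma$ be the resulting densities with respect to $\mu_n$ and its fluxes.

Squared Hellinger distances are jointly convex and homogeneous. So Proposition \ref{hypo} gives, for every $k$ and every $\sigma$ with striker $k$,
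\[
\cE_k(\sqrt F)+\|\sqrt{F^\sigma}-P_k\sqrt F\|_\sigma^2\le CN^{-2}.
\]
By Lemma \ref{gap}, $\sqrt F$ and all the $\sqrt{F^\sigma}$ are within $C_n/N$, in $L^2$, of one constant $a_N$. This constant is bounded as $N\to\infty$, uniformly in $n$. Extract weak limits of $N(\sqrt F-a_N)$ and $N(\sqrt{F^\sigma}-a_N)$. Then $N(F-a_N^2)$ and $N(F^\sigma-a_N^2)$ converge, against bounded functions, to square integrable functions $h^{(n)}$ and $h^{(n),\sigma}$. These satisfy the bounds (L2) uniformly in $n$.

Let $\varphi$ be a test function of bodies away from the ends of the block. Apply \eqref{stat} to $G=\chi(\theta)\varphi(\hat z)$. Free motion and collisions inside the block preserve $\theta$, and they give the terms of (L3). The two bonds that leave the block change $G$ by at most $C\min(1,r^2/H^\circ)$, where $H^\circ$ is the energy of the block without the body concerned. By \eqref{LE} for a larger block, the square of this bound has flux integral $O(n^{-2})+o(1)$. By \eqref{CS}, these bonds contribute $O(1/n)$ to the equation for $h^{(n)}$.

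For a fixed interval $\Lambda$, take the marginals of $h^{(n)}\mu_n$ and of its fluxes on each translate of $\Lambda$ at distance at least $\sqrt n$ from the ends. Shift them back to $\Lambda$ and average. Write them as densities with respect to $\mu$ and its fluxes, and subtract from all of them the conditional mean of the first given $H_\Lambda$.

The marginal of $\mu_n$ on $\Lambda$ has a density with respect to $\mu$ that depends only on $H_\Lambda$, is uniformly bounded, and tends to $1$. So (L2) persists. By Lemma \ref{gap}, the functions obtained are bounded in the spaces of Definition \ref{lss}. A diagonal weak limit as $n\to\infty$ satisfies (L1)--(L3), with translation covariance coming from the average over translates. Statement (b) follows from the construction and Proposition \ref{liouville}.

\emph{Proof of (a).} Let $\varphi_\sigma$ be bounded local functions on the faces with a given striker, with $\Pi_\sigma\varphi_\sigma=0$. Put $u=\chi(\theta)\varphi_\sigma(\hat z)/N$. The entropy production at $\sigma$ of any marginal containing the block is at least
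\[
\int uf^-dm_\sigma-\int(e^u-1)f^+dm_\sigma=\int uf^-dm_\sigma-\frac12\int u^2f^+dm_\sigma+O(N^{-3}).
\]
Sum over $\sigma$, average over the blocks and multiply by $N^2$. By the monotonicity statement following the definition of $S_k$, the limit is at most $\partial_IS$. Using \eqref{LE} for the quadratic term, we get
\[
\sum_\sigma\langle\xi_\sigma,\varphi_\sigma\rangle_\sigma-\frac12\operatorname{Lim}\langle\nu(\chi^2\sqrt\theta)\rangle\sum_\sigma\|\varphi_\sigma\|_\sigma^2\le\partial_IS .
\]
Optimizing over the $\varphi_\sigma$ gives (a).

\emph{Proof of (c).} On bond $k$ let $p(z,z')=(e_k(z)-e_k(z'))/\theta$. This function is antisymmetric and bounded by $Cn$. By construction,
\[
\operatorname{Lim}N\Big\langle\sum_\sigma\int p\,d\rho_\sigma\Big\rangle=\sj .
\]
We have $\langle\tilde D_k\rangle\lesssim N^{-2}$. So by \eqref{S1} and \eqref{CS}, it suffices to show that
\[
\operatorname{Lim}\big\langle\|[\ell_\sigma]_{\sqrt N}-p\|_{L^2(\hat\rho_\sigma)}^2\big\rangle=0 .
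\]
Uniform integrability holds by \eqref{UI} for the first function. For the second it holds because, by \eqref{LE}, the fourth moment of $p$ stays bounded under $\operatorname{Lim}$. It remains to prove that $\ell_\sigma-p\to0$ in measure. By \eqref{LE}, we may use the symmetric measure $\bar f(z)m_\sigma(dz)\Pi_\sigma(z,dz')$.

Use the variables $(y,v)$ of Lemma \ref{tails}. Let $\theta_y$ be the temperature of the bodies of the block to the left of $k$. Let $\bar f_k$ be the marginal of $\bar f$ on bodies $1,\dots,k$. Define $\tilde g(y,v)$ as $\int\bar f_k(y,v')\,dv'$ times the Maxwellian density in $v$ at temperature $\theta_y$.

On each shell of the block, the law of $v$ given $y$ is a three-dimensional marginal of the uniform measure on a sphere of dimension at least $\sqrt n$. Such a marginal is asymptotically Maxwellian in total variation \cite{DF}. Its temperature and $\theta_y$ are both $\theta(1+o(1))$ in probability, uniformly over the shells by scaling. The speeds divided by $\sqrt\theta$ have bounded second moments. Mixing over the shells, we get
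\[
\operatorname{Lim}\int(\sqrt{\theta_y}+|v|)\,|\bar f_k-\tilde g|=0 .
\]

By \eqref{LE}, we may replace $\bar f_k$ here by $f_k$. Since $\bar f_k$ and $\tilde g$ do not depend on $q_k$, we also get $g_{(k,+)}-\tilde g\to0$ in $L^1$ of the flux. By Markov's inequality, $g_\sigma/\tilde g\to1$ in measure on both faces. On $(k+1,-)$ we use here that the flux of $\{|v_{k+1}|>A\sqrt{\theta_y}\}$ is small for large $A$. By symmetry of the measure, the convergence holds at both $z$ and $z'$. Hence, in measure,
\[
\ell_\sigma=\log\frac{\tilde g(z')}{\tilde g(z)}+o(1)=\frac{e_k(z)-e_k(z')}{\theta_y}+o(1)=p+o(1).\qedhere
\]
\end{proof}

\subsection{The current and the entropy production}

Take $\chi=1$. Then (b) gives $\ssl=2\partial_I\varrho$, and (c) gives $\sj\ge\beta_Lj>0$. Since $\varrho$ is not constant, some interval $I$ gives $\ssl\ne0$. This completes the proof of \eqref{kappa}.

Now (a) and (c) read
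\[
4\kappa(\partial_I\varrho)^2\le\bar\varrho\,\partial_IS,\qquad\frac1{|I|}\int_IS\le-2\kappa\,\partial_I\varrho .
\]
Shrinking $I$, we get almost everywhere
\begin{equation}\label{two}
4\kappa\varrho'^2\le\varrho S',\qquad0<S\le-2\kappa\varrho' .
\end{equation}
So $\varrho$ is decreasing and positive, and $-2\varrho'/\varrho\le S'/S$. Integrating gives
\[
\log\frac{T_L}{T_R}=\int_0^1\frac{-2\varrho'}{\varrho}\le\int_0^1\frac{S'}{S}\le\log\frac{S(1-)}{S(0+)}\le\log\frac{\beta_Rj}{\beta_Lj}=\log\frac{T_L}{T_R}.
\]
Every inequality is therefore an equality. Thus $S$ is absolutely continuous, $S(0+)=\beta_Lj$, and both non-strict inequalities in \eqref{two} are equalities. It follows that $S\varrho^2=j$ and $-2\kappa\varrho^2\varrho'=j$. The boundary values of $\varrho$ now give
\[
\varrho=\sqrt T,\qquad j=\tfrac23\kappa\big(T_L^{3/2}-T_R^{3/2}\big),\qquad S=j/T .
\]
Since $ND^{(\lfloor xN\rfloor)}\to S(x)-\beta_Lj$, this proves parts 1 and 3 of Theorem \ref{main}.

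\subsection{The local temperature}

It remains to exclude a mixture of temperatures. Let $\zeta$ be a smooth function with values in $[0,1]$ that vanishes on $(0,\varepsilon]$ and equals $1$ on $[2\varepsilon,\infty)$. Apply Proposition \ref{blowup} with $\chi=\theta^{-1/6}\zeta(\theta)$ and $a=2/3$.

The average of $r_k^{1/3}$ over the block is at most $C\theta^{1/6}$. So \eqref{crude}, applied with $1-\zeta$, turns (b) into
\[
\ssl=3\partial_I\omega+O(\varepsilon^{1/12}).
\]
By (a), \eqref{kappa} and Jensen's inequality, $\kappa\ssl^2\le\bar\varrho^{1/3}\partial_IS$. Let $\varepsilon\to0$, shrink $I$, and use $S'=4\kappa\varrho'^2/\varrho$. We obtain
\[
|\omega'|\le\big|(\varrho^{2/3})'\big|\quad\text{almost everywhere.}
\]
The function $\varrho^{2/3}$ is monotone and has the same boundary values as $\omega$. Hence $\omega=\varrho^{2/3}=T^{1/3}$.

Consider a block of $n$ bodies starting at $\lfloor xN\rfloor$. By \eqref{LE}, as $N\to\infty$ and then $n\to\infty$,
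\[
\nu(\theta^{1/2})\to T(x)^{1/2},\qquad\nu(\theta^{1/3})\to T(x)^{1/3}.
\]
Since $u\mapsto u^{2/3}$ is strictly concave, $\theta\to T(x)$ in probability. By \eqref{LE} again, the law of the block is then close in total variation to a mixture of uniform measures on shells of temperature near $T(x)$. Their marginals on a fixed number of bodies converge to the Gibbs law at $T(x)$. This proves part 2. Together with Proposition \ref{exist} and \eqref{clausius}, it completes the proof of Theorem \ref{main}. \qed

\end{document}
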